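\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Def}{Definition}
\newtheorem{Lem}{Lemma}
\newtheorem{Rem}{Remark}
\newtheorem{Prop}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\supp}{supp}

\title{Failure of linear growth for iterations of Hamiltonian diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a closed symplectic manifold with $\pi_2=0$ and a smooth Hamiltonian diffeomorphism $f\neq \Id$ of it such that $\liminf_{k\to\infty}\|df^k\|/k=0$. This solves a problem posed by Polterovich in 2001. The manifold is a nilmanifold and $f$ is autonomous. Along a subsequence, the growth can be made slower than linear by any prescribed subpolynomial factor.
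\end{abstract}

\section{Introduction}

Let $f$ be a diffeomorphism of a closed Riemannian manifold $M$. Its growth sequence is
\[
\Gamma_k(f)=\max\Big\{\max_{p\in M}|d_pf^k|,\ \max_{p\in M}|d_pf^{-k}|\Big\},\qquad k\in\mathbb N .
\]
Suppose that $(M,\omega)$ is symplectic, that $\pi_2(M)=0$, and that $f\neq\Id$ is Hamiltonian. Polterovich \cite{P} showed that $\Gamma_k(f)$ tends to infinity, at least as fast as a filling function of $(M,\omega)$. In particular, the iterates of $f$ do not return to the identity in the $C^1$-topology. Sugimoto \cite{S} extended this non-recurrence to negatively monotone manifolds, where Ono \cite{O} had excluded Hamiltonian circle actions and Atallah and Shelukhin \cite{AtS} had excluded Hamiltonian torsion. Recent results on non-recurrence in weaker topologies can be found in \cite{AlS}.

The quantitative question behind these results is how slowly $\Gamma_k(f)$ can grow. Integrable twists grow exactly linearly, and they exist on every symplectic manifold. The matching lower bound
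\begin{equation}\label{linear}
\Gamma_k(f)\ge ck\quad\text{for some $c>0$ and all $k$}
\end{equation}
holds when the lift of $\omega$ to the universal cover has a bounded primitive (\cite{P}, see also \cite{Ba}). It also holds on the two-torus \cite{PS}, and whenever the orbits of the canonical lift of $f$ to the universal cover have uniformly bounded diameter \cite{P}. Polterovich \cite{P} and Borichev \cite{Bo} constructed symplectomorphisms of the two-torus with unbounded sublinear growth, but these maps are not Hamiltonian.

In \cite[Section 1.4]{P}, Polterovich posed the following open problem: find a closed symplectic manifold with $\pi_2=0$ and a Hamiltonian diffeomorphism $f\neq\Id$ which violates \eqref{linear}. As far as we know, no example has been found since. We construct one in this paper.

Our conventions are $\T=\R/\Z$ and
\[
\omega(X_H,\cdot)=-dH,\qquad \{H,F\}=dF(X_H)=\omega(X_H,X_F).
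\]
We write $\phi_H^t$ for the flow of $X_H$, $\phi_H$ for its time-one map, and $\Ham(M,\omega)$ for the group of Hamiltonian diffeomorphisms. If $W$ is a symplectomorphism, then $\phi^t_{H\circ W}=W^{-1}\phi_H^tW$.

\begin{Thm}[failure of linear growth]\label{main}
There are a closed nilmanifold $M$, so that in particular $\pi_2(M)=0$, and a family $\Omega$ of symplectic forms on $M$, parametrized by a non-empty open subset of a Euclidean space, with the following properties.
\begin{enumerate}
\item Let $u:\mathbb N\to[1,\infty)$ satisfy $\log u(k)/\log k\to0$. For a residual set of $\omega\in\Omega$, there is a function $H\in C^\infty(M)$ such that $\phi_H\neq\Id$ and
\[
\liminf_{k\to\infty}\ \frac{u(k)\,\Gamma_k(\phi_H)}{k}=0 .
\]
\item For every integer $m\ge2$, there is $\delta>0$ such that the same conclusion holds with $u(k)=k^\delta$ and $H\in C^m(M)$.
\end{enumerate}
\end{Thm}

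Part (1) with $u=1$ solves Polterovich's problem. Taking products with the identity, we also obtain examples on negatively monotone manifolds with $\pi_2\neq0$.

\begin{Rem}
The theorem concerns a subsequence of the iterates. We do not claim that $\Gamma_k(\phi_H)=o(k)$ along all of them, and we make no claim about standard tori. Our manifold has dimension $592$, which we have not tried to minimize.
\end{Rem}

We start from a Hamiltonian $h(s)$, where $s$ is a circle-valued coordinate. Its $k$-th iterate has a shear $kh''(s)\,ds\otimes ds$. We conjugate the flow by a map which moves points by large amounts $\kappa^{-1}\Delta_j$ along vectors forming symplectic pairs $(j,j^*)$. This adds to the shear a sum of terms $\kappa^{-2}d\Delta_j\otimes d\Delta_{j^*}$, whose two factors are evaluated at the two ends of an orbit segment. The main step is to make these terms cancel the shear to leading order at \emph{every} point, while the Hamiltonian changes very little. For this, each $d\Delta_j$ which contributes must be nearly proportional to $ds$. We obtain this from a second-order drift, which exists because the lattice of $M$ is twisted.

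The limiting procedure is the method of Anosov and Katok \cite{AK}, in the Baire category form of Fathi and Herman \cite{FH}. Flows of this kind for irrational symplectic forms go back to Zehnder \cite{Z}. The idea of compensating an error by a quadratic effect of oscillations appears in the work of Nash \cite{N}, and, on a nilmanifold, in Thurston's example in \cite{Su}.

\section{A nilmanifold and its symplectic forms}

Put $K=576$. We use coordinates $(\sigma,\eta,\rho,\theta,z)$ on $\R^{592}=(\R^3)^4\times\R^{K+4}$, and we put $\xi=z_1$. Let $M$ be the quotient of $\R^{592}$ by the group generated by the integer translations in all coordinates other than $\xi$ and by the map
\begin{equation}\label{deck}
(\sigma,\eta,\rho,\theta,z)\longmapsto\big(\sigma,\ \eta+\sigma,\ \rho,\ \theta+\rho,\ z+(1,0,\dots,0)\big).
\end{equation}
This is the mapping torus of a unipotent automorphism of $\T^{591}$, so it is a closed nilmanifold. We give it the metric for which the components of
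\[
d\sigma,\quad d\eta-\xi\,d\sigma,\quad d\rho,\quad d\theta-\xi\,d\rho,\quad dz
\]
are orthonormal. On $\R^{592}$, this metric is comparable to the Euclidean one up to a factor $O(1+|\xi|)$.

\begin{Def}
Let $\Omega$ be the set of constant symplectic forms on $\R^{592}$ whose Poisson brackets are
\[
\{\sigma_i,\theta_{i'}\}=L_{ii'},\qquad \{\eta_i,\rho_{i'}\}=-L_{ii'},\qquad \{z_i,z_{i'}\}=P_{ii'},
\]
where $L$ is invertible, $P$ is invertible and skew-symmetric, and all other pairs of coordinates commute. A form in $\Omega$ is called rational if $L$ and $P$ have rational entries.
\end{Def}

Since $\{\eta_i+\sigma_i,\theta_{i'}+\rho_{i'}\}=0$, the map \eqref{deck} preserves these brackets. So every $\omega\in\Omega$ descends to $M$. The rational forms are dense in $\Omega$.

Put $s=\sigma_1$ and $H_0=h(s)$, where $h:\T\to\R$ satisfies
\[
h'(s)=\frac{\sin^3 2\pi s}{6\pi},\qquad h''(s)=\sin^22\pi s\,\cos2\pi s .
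\]
On $\R^{592}$, the flow of $H_0$ is $p\mapsto p+th'(s)X_s$, where $X_s=\sum_iL_{1i}\partial_{\theta_i}$. Thus
\begin{equation}\label{shear}
d\phi_{H_0}^t(Z)=Z+t\,h''(s)\,ds(Z)\,X_s .
\end{equation}
Theorem \ref{main} will follow from the next proposition, which is proved in Section 4.

\begin{Prop}\label{step}
For every $m\ge2$, there is $\delta(m)>0$ with the following property. Let $\omega\in\Omega$ be rational. For all large integers $G$, there are $\omega_G\in\Omega$, $W_G\in\Ham(M,\omega_G)$ and $k_G\in\mathbb N$ such that, as $G\to\infty$,
\begin{gather*}
\omega_G\to\omega,\qquad k_G\to\infty,\qquad \|H_0\circ W_G-H_0\|_{C^m}\to0,\\
\Gamma_{k_G}(\phi_{H_0\circ W_G})=O\big(k_G^{1-\delta(m)}\big).
\end{gather*}
Here the flow is taken with respect to $\omega_G$.
\end{Prop}

We introduce the variables on which the generators of $W_G$ will depend. Fix a rational $\omega$. Choose linearly independent $q_1,q_2\in\Z^3$ orthogonal to the first row of $L$, and put
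\[
r=\eta_1,\qquad \varrho=(q_1\cdot\rho,\ q_2\cdot\rho),\qquad \vartheta=(q_1\cdot\theta,\ q_2\cdot\theta).
\]
For $1\le j\le K$, put $j^*=K+1-j$. Extend $\xi$ to a rational Darboux basis of the linear forms in $z$, and clear denominators. This gives integer linear forms $y,x_1,\dots,x_K$ in $z$ and a number $c_0>0$ such that $\xi,y,x_1,\dots,x_K$ are linearly independent,
\begin{equation}\label{pairs}
\{x_j,x_{j^*}\}=c_0\qquad(1\le j\le K/2),
\end{equation}
and all other pairs among $s,r,\varrho_i,\vartheta_i,y,\xi,x_j$ commute.

Let $S$ be the quotient of $\R^8$, with coordinates $(s,r,\varrho,\vartheta,y,\xi)$, by the integer translations in the first seven coordinates and the map
\[
(s,r,\varrho,\vartheta,y,\xi)\longmapsto(s,\ r+s,\ \varrho,\ \vartheta+\varrho,\ y,\ \xi+1).
\]
We give $S$ the metric with orthonormal coframe $ds$, $dr-\xi ds$, $d\varrho$, $d\vartheta-\xi d\varrho$, $dy$, $d\xi$. The functions above define a smooth map
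\[
\pr:M\longrightarrow S\times\T^K .
\]
We write points of $S\times\T^K$ as $(\zeta,x)$.

\section{Amplitudes and drift}

This section takes place on $S\times\T^K$ and does not involve $\omega$. Let $G$ be a large integer. Constants in $O(\cdot)$ are independent of $G$ and of the points considered. Put
\[
G_j=G^{2j}\quad(0\le j\le K),\qquad Q=G^2G_K,\qquad n=Q^2,\qquad \Lambda=12G_K .
\]
Then $G_jG_{j^*}=Q$ and $\Lambda/Q=O(G^{-2})$. Consider the vector field
\[
V=\partial_\xi+Q^{-1}\partial_y
\]
on $S$. Its flow $V^\lambda$ has Lipschitz constant $O(1+|\lambda|)$. For a function $F$ on $S$ and a number $\lambda$, we write $F^\lambda=F\circ V^\lambda$. Put
\[
\beta(s)=(\beta_1(s),\beta_2(s))=\Big(\frac{h'(s)}{10},\ nQG\,h'(s)\Big).
\]
Let $\Theta:S\to S$ be the map which adds $\beta(s)$ to $\vartheta$. It commutes with $V^\lambda$.

\paragraph{Cut-off functions.}
Fix the following smooth functions $\T\to[0,1]$, independent of $G$.
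\begin{itemize}
\item Functions $\chi_1,\chi_2$ with $\chi_1^4+\chi_2^4=1$, each supported in an open arc of length less than $1$. We fix lifts of these two arcs to intervals in $\R$.
\item Functions $\alpha_1,\dots,\alpha_4$ with $\sum\alpha_i^4=1$, each supported in a closed arc of length $3/10$.
\item Functions $\psi_1,\psi_2,\psi_3$ with $\sum\psi_b^2=1$, where $\psi_b$ is supported in a closed arc $J_b$ of length $2/5$.
\item For $1\le b,b'\le3$, a function $c_{bb'}$ which equals $1$ near the arc $J_{b'}-J_b$ of length $4/5$, and which is supported in the interior of a closed arc $D_{bb'}$ of length $9/10$.
\end{itemize}

\paragraph{Charts.}
The function $w=\xi-Qy:S\to\T$ satisfies $Vw=0$. For each of the four choices of $\chi,\chi'\in\{\chi_1,\chi_2\}$, let $U\subset S$ be the open set where $y$ and $w$ lie in the corresponding arcs, and put $\chi_U=\chi(y)\chi'(w)$. Then $\sum_U\chi_U^4=1$.

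A point of $U$ has a lift to $\R^8$ for which $y$ and $\xi-Qy$ lie in the chosen intervals. This lift is unique up to integer translations in $(s,r,\varrho,\vartheta)$, and it has $|\xi|=O(Q)$. Its $\vartheta$-coordinate therefore defines a map $\vartheta^U:U\to\T^2$ with
\[
V\vartheta^U=0,\qquad \vartheta^U\circ\Theta=\vartheta^U+\beta(s),\qquad |d\vartheta^U|=O(Q).
\]
Since $\Lambda/Q\to0$, we have the following for large $G$:
\begin{equation}\label{stay}
\zeta\in\supp\chi_U,\ |\lambda|\le\Lambda\quad\Longrightarrow\quad V^\lambda\zeta\in U,\quad \vartheta^U(V^\lambda\zeta)=\vartheta^U(\zeta).
\end{equation}
An expression containing the factor $\chi_U$ is understood to be zero outside $U$.

\paragraph{Windows.}
A \emph{$(b,b')$-window} is a connected component $I$ of the set
\[
\{s\in(0,1)\mid \beta_2(s)\bmod 1\in D_{bb'}\}
\]
which contains a point $s_I$ with $|h''(s_I)|\ge1/G$. We fix such a point for each window.

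Within distance $3/(nQ)$ of $s_I$, we have $nQ/2\le|\beta_2'|\le nQG$. So $I$ is a compact interval of length at least $9/(10nQG)$, there are finitely many windows, and
\begin{equation}\label{short}
|s-s_I|\le \frac{2}{nQ}\qquad(s\in I).
\end{equation}
Since $\sin^22\pi s_I\ge1/G$, we have $G^{-3/2}\le60\pi|\beta_1(s_I)|\le1$. Hence we can choose an integer $l_I=O(G^2)$ such that
\[
\gamma_I=l_I\beta_1(s_I)\quad\text{satisfies}\quad \Big|\gamma_I-\frac13\Big|\le\frac1{100}.
\]
Choose also integers $0\le n_I\le n$ and $0\le n_I'<Q$ with $|n_I+n_I'/Q-ns_I|\le1/Q$. Using lifts with $s\in(0,1)$, we define a $\T$-valued function
\[
R_I=n(r-s\xi)+n_I\xi+n_I'y
\]
on the subset $\{s\neq0\}$ of $S$. It is invariant under $\Theta$, and
\[
dR_I=n(dr-\xi ds)+(n_I-ns)\,d\xi+n_I'\,dy,\qquad VR_I=n_I+n_I'/Q-ns .
\]
So for $s\in I$ we have
\begin{equation}\label{phase}
|dR_I|=O(n),\quad VR_I=O(1/Q),\quad V^2R_I=0,\quad d(VR_I)=-n\,ds .
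\end{equation}
Here and below, $V^2F$ means $V(VF)$. The last identity in \eqref{phase} is the source of the drift.

\paragraph{Amplitudes.}
There are $4\cdot9\cdot4\cdot2=K/2$ labels $(U,b,b',i,\varepsilon)$, where $U$ is a chart, $1\le b,b'\le3$, $1\le i\le4$ and $\varepsilon\in\{0,1/4\}$. Number them by $j=1,\dots,K/2$, and give $j^*$ the same label as $j$. For $j\le K/2$ and $s$ in a $(b,b')$-window $I$, put
\begin{align*}
A_j&=\chi_U\,\psi_b(\vartheta_2^U)\,\alpha_i(l_I\vartheta_1^U),& \mu_j&=h''(s_I),\\
A_{j^*}&=\chi_U\,\psi_{b'}(\vartheta_2^U)\,\alpha_i(l_I\vartheta_1^U-\gamma_I),& \mu_{j^*}&=1 .
\end{align*}
For all $1\le j\le K$ and $s$ in a $(b,b')$-window $I$, define
\begin{align*}
a_j&=G_j\,c_{bb'}(\beta_2(s))\,A_j\,\big(2+\mu_j\sin2\pi(R_I+\varepsilon)\big)^{1/2},\\
f_j&=\mu_jA_j^2\cos2\pi(R_I+\varepsilon).
\end{align*}
Extended by zero, $a_j$ is a smooth function on $S$. We call a point of $S$ \emph{$j$-good} if $s$ lies in a $(b,b')$-window and $\beta_2(s)\in J_{b'}-J_b$. Near such a point, the factor $c_{bb'}(\beta_2(s))$ equals $1$.

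\begin{Lem}\label{separate}
For $|\lambda|\le\Lambda$, the distance between $\supp a_j$ and $V^\lambda(\supp a_{j^*})$ is at least $Q^{-4}$.
\end{Lem}

\begin{proof}
Suppose that a path of length less than $Q^{-4}$ joins the two sets. Along it, $\beta_2$ varies by at most $G/Q$, and $y,w$ vary by $O(Q^{-3})$. So the path stays in $U$ and over one window $I$. The function $l_I\vartheta_1^U$ varies along it by $O(G^2Q^{-3})$. By \eqref{stay}, its value at one end lies in $\supp\alpha_i$, and its value at the other end lies in $\supp\alpha_i+\gamma_I$. These two sets are at distance more than $1/50$, which is a contradiction.
\end{proof}

\begin{Lem}\label{amplitude}
Put $F_j=a_j\,Va_j$. For $|\lambda|\le\Lambda$, we have
\begin{gather}
|a_j|\le2G_j,\qquad Va_j=O(G_j/Q),\qquad V^2a_j=O(G_j/Q^2),\label{a1}\\
|d(a_j^\lambda)|=O(G_jnQG),\qquad |d((Va_j)^\lambda)|=O(G_jnG).\label{a2}
\end{gather}
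At $j$-good points, we also have
\begin{gather}
|d(a_j^\lambda)|=O\big(G_jn(1+|\lambda|)\big),\label{a3}\\
d(F_j^\lambda)=-\pi nG_j^2\big(f_j\,ds+O(G^{-2})\big).\label{a4}
\end{gather}
\end{Lem}

\begin{proof}
On $U\cap\{s\in I\}$, we can write
\[
a_j=G_j\,c_{bb'}(\beta_2(s))\,\Phi(y,w,\vartheta_2^U,l_I\vartheta_1^U,R_I),
\]
where $\Phi$ belongs to a bounded subset of $C^\infty(\T^5)$ independent of $G$. By \eqref{stay}, composition with $V^\lambda$ amounts to replacing $y$ by $y+\lambda/Q$ and $R_I$ by $R_I+\lambda\,VR_I$. Thus $V$ acts on $\Phi$ as $Q^{-1}\partial_1+(VR_I)\partial_5$, and \eqref{phase} gives \eqref{a1}.

After this replacement, all five arguments of $\Phi$ have differentials of norm $O(n(1+|\lambda|))$. The differential of $c_{bb'}\circ\beta_2$ is $O(nQG)$, and it vanishes at $j$-good points. Together with $d(VR_I)=-n\,ds$, this gives \eqref{a2} and \eqref{a3}.

Near a $j$-good point, we have
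\[
F_j=\tfrac12V(a_j^2)=G_j^2\Big(\pi f_j\,VR_I+\tfrac12\big(2+\mu_j\sin2\pi(R_I+\varepsilon)\big)V(A_j^2)\Big).
\]
Compose with $V^\lambda$ and differentiate. The term in which the differential falls on the displayed factor $VR_I$ is $-\pi nG_j^2f_j^\lambda\,ds$. Every other term keeps a factor $O(1/Q)$, and so it is $O(G_j^2n\Lambda/Q)$. Finally, $f_j^\lambda=f_j+O(\Lambda/Q)$. This proves \eqref{a4}.
\end{proof}

\paragraph{The model isotopy.}
Let $Y_j$ be the divergence-free vector field on $S\times\T^K$ given by
\begin{equation}\label{model}
\begin{aligned}
\dot\zeta&=a_j(\zeta)\cos(2\pi x_j)\,V,\\
\dot x_l&=-\frac1{2\pi}(Va_j)(\zeta)\sin(2\pi x_j)\qquad(1\le l\le K).
\end{aligned}
\end{equation}
Let $\Psi_t$, $0\le t\le K$, be the isotopy which starts at the identity and follows $Y_j$ for $j-1\le t\le j$. We can write
\[
\Psi_t(\zeta,x)=\big(V^{\lambda(t)}\zeta,\ x(t)\big),
\]
where $\lambda(0)=0$ and $\dot\lambda=(a_j\cos2\pi x_j)\circ\Psi_t$ on the $j$-th interval. We regard $\lambda(t)$, $x(t)$ and the displacements
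\[
\Delta_j=\lambda(j)-\lambda(j-1)
\]
as functions of the initial point $(\zeta,x)$. By \eqref{a1}, the total variation of $\lambda$ on $[0,j]$ is at most $3G_j$.

\begin{Lem}\label{drift}
For $0\le t\le j$, we have
\begin{equation}\label{rough}
|d\lambda(t)|=O(G_jnQG),\qquad |dx(t)|=O(G_jnG).
\end{equation}
If $\zeta$ is $j$-good, then for every $x$ we have
\begin{equation}\label{dDelta}
d_{(\zeta,x)}\Delta_j=-\frac\pi2\,nG_j^2\big(f_j(\zeta)\,ds+O(1/G)\big).
\end{equation}
\end{Lem}

\begin{proof}
On the $j$-th interval, differentiation of \eqref{model} with respect to the initial point gives
\begin{align*}
\frac{d}{dt}\,d\lambda&=\cos(2\pi x_j)\big(d(a_j^\lambda)+Va_j\,d\lambda\big)-2\pi a_j\sin(2\pi x_j)\,dx_j,\\
\frac{d}{dt}\,dx_l&=-\frac{\sin(2\pi x_j)}{2\pi}\big(d((Va_j)^\lambda)+V^2a_j\,d\lambda\big)-Va_j\cos(2\pi x_j)\,dx_j .
\end{align*}
In $d(a_j^\lambda)$ and $d((Va_j)^\lambda)$, the number $\lambda=\lambda(t)$ is held fixed. By \eqref{a1} and \eqref{a2}, the vector $Z=(Q^{-1}d\lambda,dx)$ satisfies
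\[
|\dot Z|=O(G_jnG)+O(G_j/Q)\,|Z| .
\]
Gronwall's inequality and induction on $j$ give \eqref{rough}.

On the same interval, \eqref{model} gives the exact identity
\[
\ddot\lambda=a_j\,Va_j\cos^2(2\pi x_j)+a_j\,Va_j\sin^2(2\pi x_j)=F_j(V^{\lambda(t)}\zeta).
\]
Consequently,
\begin{equation}\label{taylor}
\Delta_j=(a_j\cos2\pi x_j)\circ\Psi_{j-1}+\int_{j-1}^j(j-t)\,F_j(V^{\lambda(t)}\zeta)\,dt .
\end{equation}
Let $\zeta$ be $j$-good. To differentiate the first term, we use \eqref{a1} and \eqref{a3}, together with \eqref{rough} and $\lambda=O(G_{j-1})$ at time $j-1$. Its differential is
\[
O\Big(G_jnG_{j-1}+\frac{G_j}{Q}\,G_{j-1}nQG+G_j\,G_{j-1}nG\Big)=O(nG_j^2/G).
\]
The differential of $F_j(V^{\lambda(t)}\zeta)$ is $d(F_j^\lambda)+VF_j\,d\lambda(t)$. By \eqref{a1}, $VF_j=O(G_j^2/Q^2)$, so
\[
|VF_j\,d\lambda(t)|=O(nG_j^2\cdot G_jG/Q)=O(nG_j^2/G).
\]
Now \eqref{dDelta} follows from \eqref{a4} and \eqref{taylor}.
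\end{proof}

At points which are not $j$-good, $d\Delta_j$ may be much larger than in \eqref{dDelta}. The windows are arranged so that its partner in the following sum then vanishes.

\begin{Prop}\label{cancel}
Let $v=(\zeta,x)$ and $v'=(\zeta',x')$, where $\zeta'=V^\lambda\Theta\zeta$ for some $|\lambda|\le6G_K$, and $x,x'$ are arbitrary. Let $s$ be the common $s$-coordinate of $\zeta$ and $\zeta'$. Then
\[
\sum_{j=1}^{K/2}\big(d_v\Delta_j\otimes d_{v'}\Delta_{j^*}-d_v\Delta_{j^*}\otimes d_{v'}\Delta_j\big)
=\frac{\pi^2Q^6}{4}\big(h''(s)\,ds\otimes ds+O(1/G)\big).
\]
\end{Prop}

\begin{proof}
If $d_v\Delta_l\ne0$, then the segment $\{V^\tau\zeta\mid|\tau|\le3G_K\}$ meets $\supp a_l$, because otherwise $\Delta_l$ vanishes near $v$. In this case, \eqref{stay} shows that $\zeta$ and $\zeta'$ lie in the chart $U$ of the label of $l$, that $\vartheta^U$ is constant on the segment, and that
\begin{equation}\label{clock}
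\vartheta^U(\zeta')=\vartheta^U(\zeta)+\beta(s).
\end{equation}
The same remarks apply to $v'$. Fix $j\le K/2$, with label $(U,b,b',i,\varepsilon)$.

Suppose that $d_v\Delta_{j^*}\otimes d_{v'}\Delta_j\neq0$. Then $s$ lies in a $(b,b')$-window $I$, and both $l_I\vartheta_1^U(\zeta)-\gamma_I$ and $l_I\vartheta_1^U(\zeta)+l_I\beta_1(s)$ lie in $\supp\alpha_i$. By \eqref{short}, their difference is $2\gamma_I+O(1/G)$, whose distance from $\Z$ exceeds $3/10$. This is impossible. So all the subtracted terms vanish.

Next, suppose that $s$ lies in a $(b,b')$-window $I$. Put
\[
T_{Ubb'}=h''(s)\,\chi_U^4\,\psi_b^2(\vartheta_2^U)\,\psi_{b'}^2(\vartheta_2^U+\beta_2(s)),
\]
where the functions on the right are evaluated at $\zeta$. We claim that, with the same convention,
\begin{multline}\label{one}
d_v\Delta_j\otimes d_{v'}\Delta_{j^*}\\
=\frac{\pi^2Q^6}{4}\Big(T_{Ubb'}\,\alpha_i^4(l_I\vartheta_1^U)\cos^22\pi(R_I+\varepsilon)\,ds\otimes ds+O(1/G)\Big).
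\end{multline}
If $\beta_2(s)\notin J_{b'}-J_b$, then $T_{Ubb'}=0$, and the left side vanishes by \eqref{clock}. Otherwise $\zeta$ is $j$-good and $\zeta'$ is $j^*$-good. We apply \eqref{dDelta} to both factors and use $n^2G_j^2G_{j^*}^2=Q^6$. It remains to compute $f_j(\zeta)f_{j^*}(\zeta')$. If $\chi_U(\zeta)=0$, then this product and $T_{Ubb'}$ are both zero. If not, then \eqref{clock} holds, and $\chi_U$ and $R_I$ change by $O(\Lambda/Q)$ from $\zeta$ to $\zeta'$. Moreover, \eqref{short} gives
\[
l_I\vartheta_1^U(\zeta')-\gamma_I=l_I\vartheta_1^U(\zeta)+O(1/G),\qquad \mu_j\mu_{j^*}=h''(s)+O(1/G).
\]
This proves \eqref{one}.

Summing \eqref{one} over $i$ and $\varepsilon$, we see that the labels with given $(U,b,b')$ contribute
\[
\frac{\pi^2Q^6}{4}\big(T_{Ubb'}\,ds\otimes ds+O(1/G)\big).
\]
This is also true if $s$ lies in no $(b,b')$-window. Indeed, the contribution is then zero, and either $\beta_2(s)\notin D_{bb'}$ or $|h''(s)|<1/G$, so that $T_{Ubb'}=O(1/G)$. Finally, $\sum_{U,b,b'}T_{Ubb'}=h''(s)$.
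\end{proof}

\section{Proof of the main theorem}

We first prove Proposition \ref{step}. Fix $m\ge2$ and a rational $\omega\in\Omega$. From now on, constants in $O(\cdot)$ may depend on $m$ and $\omega$. We write $O^*(X)$ for $O(G^CX)$, where \emph{the exponent $C$ depends only on $m$}.

In a fixed atlas of $S$ given by the coordinates of $\R^8$, the functions $y,w,\vartheta_2^U,l_I\vartheta_1^U,R_I$ are locally polynomials of degree at most two with coefficients $O(n)$. So the $C^{m+4}$-norms of $a_j$, $Y_j$ and $\Theta$ are $O^*(1)$.

\begin{Lem}\label{perturb}
Let $E_1,\dots,E_K$ be smooth vector fields on $S\times\T^K$ of $C^{m+1}$-norm at most $\epsilon$. Let $\widetilde\Psi_t$ be the isotopy which follows $Y_j+E_j$ for $j-1\le t\le j$. There is $C=C(m)$ such that, if $\epsilon\le G^{-C}$, then every smooth function $F$ satisfies
\begin{align*}
\|F\circ\Psi_t\|_{C^{m+1}}&=O^*(\|F\|_{C^{m+1}}),\\
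\|F\circ\widetilde\Psi_t-F\circ\Psi_t\|_{C^m}&=O^*(\epsilon\|F\|_{C^{m+1}}).
\end{align*}
\end{Lem}

\begin{proof}
By \eqref{rough}, $d\Psi_t=O^*(1)$. Since $\Psi_t$ preserves volume, the same bound holds for $(d\Psi_t)^{-1}$. Each higher derivative of $\Psi_t$ satisfies the variational equation, with an inhomogeneous term which is polynomial in the lower derivatives of $\Psi_t$ and in the derivatives of $Y_j$. By variation of constants and induction, the $C^{m+2}$-norms of $\Psi_t^{\pm1}$ are $O^*(1)$. This gives the first estimate.

Write $\widetilde\Psi_t=\Psi_t\circ g_t$. On the $j$-th interval, $g_t$ is generated by $\Psi_t^*E_j$, whose $C^{m+1}$-norm is $O^*(\epsilon)$. If $C$ is large, this norm is at most $1$, and so $g_t$ is $O^*(\epsilon)$-close to the identity in $C^m$. The second estimate follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Let $D$ be a large integer, depending only on $m$. Put $k=k_G=G^{2D}$, and define $\kappa>0$ by
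\begin{equation}\label{kappa}
\frac{c_0}{\kappa^2}\cdot\frac{\pi^2Q^6}{4}=k .
\end{equation}
Thus $\kappa=O(Q^3G^{-D})$. The exponents in the finitely many estimates $O^*(\cdot)$ below do not depend on $D$. We take $D$ so large that Lemma \ref{perturb} applies and that every quantity $O^*(\kappa)$ below is $o(Q^{-4})$.

\medskip
\noindent\emph{Step 1: the form and the conjugacy.}
The vectors $q_1,q_2$ are linearly independent, and so are the forms $\xi,y,x_1,\dots,x_K$. By changing the first row of $L$ and the matrix $P$, we can therefore choose $\omega_G\in\Omega$, with $\omega_G\to\omega$, such that
\[
\{s,\vartheta_1\}=\frac1{10k},\qquad \{s,\vartheta_2\}=\frac{nQG}{k},\qquad \{x_j,\xi\}=\kappa,\qquad \{x_j,y\}=\frac{\kappa}{Q}
\]
for all $j$, while the other brackets among $\xi,y,x_1,\dots,x_K$ are unchanged. By the definition of $\Omega$ and \eqref{kappa},
\[
\{r,\varrho_i\}=-\{s,\vartheta_i\}=O(\kappa^2).
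\]
Apart from these brackets and \eqref{pairs}, the coordinates of $S\times\T^K$ still commute. In the rest of this proof, all brackets and flows refer to $\omega_G$. In particular, $\phi_{H_0}^k$ covers the map $\Theta\times\Id$ of $S\times\T^K$.

We pull functions back to $M$ by $\pr$, and put
\[
B_j=\frac{1}{2\pi\kappa}\,a_j\sin2\pi x_j,\qquad W=W_G=\phi_{B_K}\circ\dots\circ\phi_{B_1}.
\]

\medskip
\noindent\emph{Step 2: comparison with the model.}
The brackets above show that $X_{B_j}$ projects to the vector field
\begin{equation}\label{true}
Y_j+E_j+\kappa^{-1}\{x_j,x_{j^*}\}\,a_j\cos(2\pi x_j)\,\partial_{x_{j^*}},
\end{equation}
where $E_j$ collects the terms containing $\{s,\vartheta_i\}$ or $\{r,\varrho_i\}$. The $C^{m+1}$-norm of $E_j$ is $O^*(\kappa)$. Every term of \eqref{true} depends only on $(\zeta,x_j)$, and vanishes for $\zeta\notin\supp a_j$.

Let $\widetilde\Psi_t$ be the isotopy of Lemma \ref{perturb}, and consider one of its trajectories. Call an index $j$ active if the $S$-component of this trajectory meets $\supp a_j$. This component is $O^*(\kappa)$-close to $V^{\lambda(t)}\zeta$. By Lemma \ref{separate}, the indices $j$ and $j^*$ cannot both be active.

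Now modify the trajectory by adding the time integral of the last term of \eqref{true}. This changes only coordinates $x_l$ with $l$ inactive, and these do not enter any of the equations along the trajectory. So the modified curve is a trajectory of the fields \eqref{true}. By uniqueness, along the isotopy defining $W$, the $S$-component and the coordinates $x_j$ with $j$ active agree exactly with those given by $\widetilde\Psi_t$.

Since $\Psi_t$ preserves $s$, Lemma \ref{perturb} yields
\begin{equation}\label{sW}
\|s\circ W-s\|_{C^m}=O^*(\kappa).
\end{equation}
In particular, $\|H_0\circ W-H_0\|_{C^m}\to0$.

\medskip
\noindent\emph{Step 3: the differential of $W$.}
Lift all the flows to $\R^{592}$, and denote the eight coordinates of $S$ by $\zeta_1,\dots,\zeta_8$. The vector fields $X_{x_j}$ and $X_{\zeta_l}$ are constant, of Euclidean norm $O(1)$. Integrating the fields $X_{B_j}$, we obtain
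\begin{equation}\label{W}
W(p)=p+\kappa^{-1}\Big(\sum_{j=1}^K\widetilde\Delta_j(p)\,X_{x_j}+\sum_{l=1}^8N_l(p)\,X_{\zeta_l}\Big).
\end{equation}
By Step 2, the coefficients are the pullbacks by $\pr$ of
\begin{align*}
\widetilde\Delta_j&=\int_{j-1}^j(a_j\cos2\pi x_j)\circ\widetilde\Psi_t\,dt,\\
N_l&=\frac1{2\pi}\sum_{j=1}^K\int_{j-1}^j\Big(\frac{\partial a_j}{\partial\zeta_l}\sin2\pi x_j\Big)\circ\widetilde\Psi_t\,dt ,
\end{align*}
the second formula being read on the cover. Along these trajectories, $\xi$ changes by at most $3G_K$. On a region $|\xi|=O(G_K)$, the Euclidean and the lifted metrics are comparable up to $O^*(1)$. On such a region, Lemma \ref{perturb} therefore gives
\begin{equation}\label{coefficients}
d\widetilde\Delta_j=d\Delta_j+O^*(\kappa),\qquad dN_l=O^*(1).
\end{equation}
It also gives $\|\Delta_j\|_{C^2}=O^*(1)$.

\medskip
\noindent\emph{Step 4: cancellation of the shear.}
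Put $g=\phi_{H_0\circ W}^k=W^{-1}\phi_{H_0}^kW$. Take $p\in\R^{592}$ with $0\le\xi(p)\le1$, and put $p'=g(p)$. Then $\xi(p')=O(G_K)$. Let $e$ and $e'$ be tangent vectors at $p$ and $p'$, of unit length in the metric of $M$. We identify all the tangent spaces with $\R^{592}$. Since $W$ is symplectic, \eqref{shear} and \eqref{sW} give
\begin{align}
\omega_G(d_pg\,e,e')&=\omega_G\big(d\phi_{H_0}^k\,d_pW e,\ d_{p'}W e'\big)\notag\\
&=\omega_G(d_pW e,d_{p'}W e')-k\big(h''(s(p))\,ds(e)\,ds(e')+O^*(\kappa)\big).\label{total}
\end{align}
We expand the first term using \eqref{W} and \eqref{coefficients}. All brackets among the $x_j$ and $\zeta_l$ other than \eqref{pairs} are $O(\kappa)$. Hence
\begin{multline}\label{quadratic}
\omega_G(d_pW e,d_{p'}W e')\\
=\frac{c_0}{\kappa^2}\Big(\sum_{j=1}^{K/2}\big(d\Delta_j(e)\,d\Delta_{j^*}(e')-d\Delta_{j^*}(e)\,d\Delta_j(e')\big)+O^*(\kappa)\Big).
\end{multline}

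Let $\zeta$ and $\zeta'$ be the images of $p$ and $p'$ in $S$. By Step 2, the images of $W(p)$ and $W(p')$ are $O^*(\kappa)$-close to $V^{\lambda}\zeta$ and $V^{\lambda'}\zeta'$ respectively, for some $|\lambda|,|\lambda'|\le3G_K$. Since $W(p')=\phi_{H_0}^k(W(p))$, the point $\zeta'$ is $O^*(\kappa)$-close to $V^{\lambda-\lambda'}\Theta\zeta$.

Replace $\zeta'$ by the latter point, keeping the components of the projection of $e'$ in the orthonormal frame. This changes the sum in \eqref{quadratic} by $O^*(\kappa)$, because $\|\Delta_j\|_{C^2}=O^*(1)$. The projections of $e$ and $e'$ have length $O(1)$, because $\pr$ does not depend on $G$. So Proposition \ref{cancel} and \eqref{kappa} give
\[
\omega_G(d_pW e,d_{p'}W e')=k\big(h''(s(p))\,ds(e)\,ds(e')+O(1/G)\big).
\]
The main terms in \eqref{total} cancel, and we conclude that
\[
\omega_G(d_pg\,e,e')=\omega_G(e,d_{p'}g^{-1}e')=O(k/G)
\]
for all $p$, $e$ and $e'$. The forms $\omega_G$ converge to $\omega$, so they are uniformly non-degenerate on $M$. Therefore
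\[
\Gamma_k(\phi_{H_0\circ W})=O(k/G)=O\big(k^{1-1/(2D)}\big).
\]
This proves the proposition with $\delta(m)=1/(2D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We prove (1) first. Let $\mathcal A$ be the closure in $\Omega\times C^\infty(M)$ of
\[
\mathcal A_0=\{(\omega,H_0\circ W)\mid\omega\in\Omega,\ W\in\Ham(M,\omega)\}.
\]
It is a Polish space. For $i\in\mathbb N$, let $\mathcal O_i$ be the set of pairs $(\omega,H)\in\mathcal A$ such that $\phi_H\neq\Id$ and
\[
u(k)\,\Gamma_k(\phi_H)<k/i\quad\text{for some }k\ge i .
\]
This set is open. We show that it is dense.

Let $\mathcal V\subset\mathcal A$ be non-empty and open. It contains a pair $(\omega_0,H_0\circ W)\in\mathcal A_0$. Choose a time-dependent Hamiltonian generating $W$, and let $W^\omega$ be its time-one map with respect to $\omega\in\Omega$. The map $\omega\mapsto W^\omega$ is continuous in the $C^\infty$-topology. So
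\begin{equation}\label{section}
(\omega,H_0\circ W^\omega)\in\mathcal V\quad\text{for all $\omega$ near $\omega_0$}.
\end{equation}
Fix a rational $\omega$ satisfying \eqref{section}. For some $m\ge2$, the set $\mathcal V$ contains all pairs in $\mathcal A$ which are sufficiently close to $(\omega,H_0\circ W^\omega)$ in $\Omega\times C^m(M)$. Apply Proposition \ref{step} to $\omega$ and $m$, and put
\[
H_G=H_0\circ W_G\circ W^{\omega_G}.
\]
Then $(\omega_G,H_G)\in\mathcal V$ for large $G$. The map $\phi_{H_G}$ is conjugate to $\phi_{H_0}$, so it is not the identity. Moreover,
\[
\Gamma_{k_G}(\phi_{H_G})\le\Gamma_1(W^{\omega_G})^2\,\Gamma_{k_G}(\phi_{H_0\circ W_G})=O\big(k_G^{1-\delta(m)}\big).
\]
Since $u(k)=o(k^{\delta(m)})$, this pair belongs to $\mathcal O_i$ for large $G$. Thus $\mathcal O_i$ is dense.

By Baire's theorem, $\mathcal G=\bigcap_i\mathcal O_i$ is a dense $G_\delta$ subset of $\mathcal A$. Every pair $(\omega,H)\in\mathcal G$ satisfies the conclusion of (1).

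It remains to see that the projection of $\mathcal G$ to $\Omega$ is residual. By \eqref{section}, the projection of every non-empty open subset of $\mathcal A$ has non-empty interior. So the preimage in $\mathcal A$ of a meagre subset of $\Omega$ is meagre. Since $\mathcal A$ projects onto $\Omega$, it follows that the projection of $\mathcal G$ is non-meagre in every non-empty open subset of $\Omega$. This projection is an analytic set, so it has the Baire property \cite{K}. Hence it is residual.

For (2), fix $m\ge2$ and take the closure of $\mathcal A_0$ in $\Omega\times C^m(M)$ instead. The quantity $\Gamma_k(\phi_H)$ still depends continuously on $(\omega,H)$. The same argument, using Proposition \ref{step} for this $m$ only, applies with $u(k)=k^{\delta(m)/2}$.
\end{proof}

\begin{thebibliography}{AtS}

\bibitem[AlS]{AlS} H. Alizadeh and E. Shelukhin, \emph{Invariant sets and spectral rigidity of Hamiltonian diffeomorphisms}, arXiv:2610.12279.

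\bibitem[AK]{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970), 1--35.

\bibitem[AtS]{AtS} M. S. Atallah and E. Shelukhin, \emph{Hamiltonian no-torsion}, arXiv:2008.11758.

\bibitem[Ba]{Ba} Y. Bae, \emph{The growth sequence of symplectomorphisms on symplectically hyperbolic manifolds}, arXiv:1211.2523.

\bibitem[Bo]{Bo} A. Borichev, \emph{Slow area-preserving diffeomorphisms of the torus}, arXiv:math/0304199.

\bibitem[FH]{FH} A. Fathi and M. R. Herman, \emph{Existence de diff\'eomorphismes minimaux}, Ast\'erisque 49 (1977), 37--59.

\bibitem[K]{K} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem[N]{N} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954), 383--396.

\bibitem[O]{O} K. Ono, \emph{Obstruction to circle group actions preserving symplectic structure}, Hokkaido Math. J. 21 (1992), 99--102.

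\bibitem[P]{P} L. Polterovich, \emph{Growth of maps, distortion in groups and symplectic geometry}, Invent. Math. 150 (2002), 655--686. Section numbers refer to arXiv:math/0111050.

\bibitem[PS]{PS} L. Polterovich and J.-C. Sikorav, \emph{A linear isoperimetric inequality for the punctured Euclidean plane}, arXiv:math/0106216.

\bibitem[S]{S} Y. Sugimoto, \emph{No $C^1$-recurrence of iterations of symplectomorphisms}, arXiv preprint, 2023.

\bibitem[Su]{Su} D. Sullivan, \emph{A counterexample to the periodic orbit conjecture}, Publ. Math. IH\'ES 46 (1976), 5--14.

\bibitem[Z]{Z} E. Zehnder, \emph{Remarks on periodic solutions on hypersurfaces}, in: Periodic Solutions of Hamiltonian Systems and Related Topics, Reidel, 1987, 267--279.

\end{thebibliography}

\end{document}
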